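\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\G}{{\mathcal G}}
\newcommand{\id}{{\rm id}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\A}{{\bf A}}
\newcommand{\x}{{\bf x}}
\newcommand{\ba}{{\bf a}}
\newcommand{\Rx}{R[{\bf x}]}
\newcommand{\Kx}{K[{\bf x}]}

\begin{document}

\title{Polynomial automorphisms with diagonalizable fibers
and the dimension of the base ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a noetherian domain over a field $k$. Kuroda asked whether a
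group of automorphisms of $R[x_1,\ldots,x_n]$ is diagonalizable once it is
diagonalizable over the field of fractions of $R$. He proved this for $n=2$
when $R$ is a PID. For $n=2$ and $k$ with enough roots of unity, we show that
the answer is affirmative exactly when $R$ is seminormal, $\Pic R=0$ and
$\dim R\le1$. In particular, for $R=\C[a,b]$, the $R$-algebra $R[x_1,x_2]$
has a non-diagonalizable automorphism of order four. For general $n$, we
extend Kuroda's criterion to seminormal rings and show that its numerical
hypothesis is sharp. To this end we construct, over any field, an
$\A^2$-fibration over the affine plane which is not locally trivial. This
disproves the Dolgachev--Weisfeiler conjecture in relative dimension two and
characteristic zero.
\end{abstract}

\section{Introduction}\label{sect:intro}

Let $k$ be a field, $R$ a $k$-domain with field of fractions $K$, and
$\Rx=R[x_1,\ldots,x_n]$. We write $\phi\in\Aut_R\Rx$ as
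$(\phi(x_1),\ldots,\phi(x_n))$ and compose automorphisms as maps of rings.
Let $D_n(k)$ be the group of all $\delta_{\ba}=(a_1x_1,\ldots,a_nx_n)$ with
$\ba\in(k^*)^n$. A subgroup $G$ of $\Aut_R\Rx$ is {\it diagonalizable} if one
of its conjugates lies in $D_n(k)$. For a prime ideal $\p$ of $R$ with
residue field $\kappa(\p)$, let $G_{\p}$ be the group induced by $G$ on
$\kappa(\p)[\x]$. Kuroda~\cite{Kur} posed two problems.

\begin{problem}\label{prob:1}
If $G_{(0)}$ is diagonalizable, must $G$ be diagonalizable?
\end{problem}

\begin{problem}\label{prob:2}
If every $G_{\p}$ is diagonalizable, must $G$ be diagonalizable?
\end{problem}

The two problems coincide when $n=2$. In either of them, $G_{(0)}$ is
conjugate to $\{\delta_{\ba}\mid\ba\in\G\}$ for a subgroup $\G$ of $(k^*)^n$.
Let $\gamma_i$ be the character $\ba\mapsto a_i$ of $\G$, and $\Gamma$ the
group generated by $\gamma_1,\ldots,\gamma_n$, written additively. We denote
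by $\Gamma^{(i)}$ the subgroup, and by $\Sigma^{(i)}$ the submonoid,
generated by the $\gamma_j$ with $j\ne i$.

The main theorem of \cite{Kur} gives affirmative answers in two situations.
The first is $n=2$ and $R$ a PID; for affine PIDs over $\C$ this is due to
Kraft--Russell~\cite{KR}. The second is Problem~\ref{prob:2} for a regular
UFD $R$, when $\Gamma^{(i)}\ne\Gamma$ for at least $n-1$ indices $i$.
Kuroda--Kutzschebauch--Pe\l ka~\cite{KKP} later treated holomorphic families
of actions on the plane over open Riemann surfaces, and left parameter spaces
of higher dimension open.

Our main result determines the noetherian domains over which
Problem~\ref{prob:1} has an affirmative answer for $n=2$. Call a pair of
coprime integers $(d,e)$ with $0<e<d$ {\it admissible} if $e$ does not divide
$d+1$, the integer $d+e+1$ is nonzero in $k$, and $k$ contains a primitive
$d$-th root of unity $\zeta$. For example, $(4,3)$ is admissible whenever $k$
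contains a primitive fourth root of unity, and $(7,3)$ is admissible for an
algebraically closed field of characteristic two.

Recall that $R$ is {\it seminormal} if every $t\in K$ with $t^2,t^3\in R$
belongs to $R$. Consider the condition
\begin{equation}\label{eq:cond}
R\text{ is seminormal},\qquad \Pic R=0,\qquad \dim R\le 1 .
\end{equation}

\begin{thm}\label{thm:main}
Let $R$ be a noetherian $k$-domain, and $n=2$.

\noindent{\rm (i)} If $R$ satisfies \eqref{eq:cond}, then
Problem~$\ref{prob:1}$ has an affirmative answer.

\noindent{\rm (ii)} If $R$ does not satisfy \eqref{eq:cond}, then for every
admissible $(d,e)$ there exists $\sigma\in\Aut_RR[x_1,x_2]$ which is conjugate
to $(\zeta x_1,\zeta^ex_2)$ over $K$, and for which $\langle\sigma\rangle$ is
not diagonalizable.
\end{thm}

A noetherian normal domain satisfies \eqref{eq:cond} only if it is a PID.
Hence Kuroda's theorem has the following converse.

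\begin{cor}\label{cor:PID}
Assume that $k$ is algebraically closed or contains a primitive fourth root
of unity. Let $R$ be a noetherian normal $k$-domain, and $n=2$. Then
Problem~$\ref{prob:1}$ has an affirmative answer for all $G$ if and only if
$R$ is a PID.
\end{cor}

For $R=\C[a,b]$ we obtain an automorphism of order four which stays
non-diagonalizable even over $\C[[a,b]]$ (Proposition~\ref{prop:dim2}).
Conjugation is always understood over $R$: we do not decide whether this
automorphism is linearizable as an automorphism of $\C^4$.

For base rings of arbitrary dimension, we prove the following.

\begin{thm}\label{thm:n}
{\rm (i)} Let $n\ge2$, and let $R$ be a noetherian seminormal $k$-domain with
$\Pic R=0$. Then Problem~$\ref{prob:2}$ has an affirmative answer if
$\gamma_i\notin\Sigma^{(i)}$ for at least $n-1$ indices $i$.

\noindent{\rm (ii)} Let $n\ge3$, $R=k[a,b]$, and let ${\mathcal H}\ne\{1\}$ be
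a subgroup of $k^*$. Then Problem~$\ref{prob:2}$ has a counterexample with
$\G=\{1\}^2\times{\mathcal H}^{n-2}$.
\end{thm}

Since $\Gamma^{(i)}\ne\Gamma$ implies $\gamma_i\notin\Sigma^{(i)}$, part (i)
weakens Kuroda's hypotheses on both the ring and the group. In (ii), we have
$\Gamma^{(i)}\ne\Gamma$ for exactly $n-2$ indices, so the number $n-1$ cannot
be lowered.

\begin{cor}\label{cor:small}
Let $R$ be as in Theorem~$\ref{thm:n}$ {\rm (i)}, and $n=2$. Then
Problem~$\ref{prob:1}$ has an affirmative answer unless $\G$ is generated by
$(\zeta,\zeta^e)$, where $\zeta$ is a primitive $d$-th root of unity, $0<e<d$
and $\gcd(d,e)=1$.
\end{cor}

Thus, for such a ring of dimension at least two and characteristic zero, the
answer is now known for every $\G$ except the cyclic groups with
$e\mid d+1$. We leave these open. They include the group generated by
$(-1,-1)$.

Part (ii) of Theorem~\ref{thm:n} comes from the next result. An
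{\it $\A^r$-fibration} over $R$ is a finitely generated flat $R$-algebra all
of whose fibers are polynomial rings in $r$ variables.

\begin{thm}\label{thm:DW}
Let $k$ be any field, $A=k[a,b]$, $Q=az+b^2$, and
$$
B=A[x,y,z]\big/\bigl((z^5Q+a^7)x+Q^4y-z\bigr).
$$
Then $B$ is an $\A^2$-fibration over $A$, and $B[w]$ is a polynomial ring in
three variables over $A$. For $\m=(a,b)$, the algebra $B_{\m}$ is not a
polynomial ring over $A_{\m}$.
\end{thm}

The Dolgachev--Weisfeiler conjecture~\cite[3.8.5]{VD} predicts that
$\A^r$-fibrations over a regular base are locally trivial.
Asanuma~\cite{Asa} gave counterexamples in positive residue characteristic.
In characteristic zero, Sathaye~\cite{Sat} proved the case $r=2$ over discrete
valuation rings, and counterexamples with $r=3$ were found recently
\cite{OAI,ADWW}. The latter already answer Problem~\ref{prob:2} negatively for
$n\ge4$. As far as we know, the case $r=2$ was open in characteristic zero
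(see \cite{BP,Gho}). Our example resembles the candidates of V\'en\'ereau
type studied in \cite{BP}, but we do not settle V\'en\'ereau's own example.

Section~\ref{sect:grading} collects facts on gradings. In
Section~\ref{sect:cent}, we define a homomorphism on a subgroup of the
centralizer of $(\zeta x_1,\zeta^ex_2)$ which keeps one term of each
elementary factor and lowers its degree. We show that it preserves
integrality of coefficients. This is the key to Theorem~\ref{thm:main} (ii),
which is proved in Section~\ref{sect:counter}. The affirmative results are
proved in Sections~\ref{sect:res} and \ref{sect:dim1}, and
Theorems~\ref{thm:DW} and \ref{thm:n} (ii) in Section~\ref{sect:DW}.

\section{Gradings}\label{sect:grading}

Give $x_i$ the degree $\gamma_i$ in $\Kx$, and take $\psi\in\Aut_K\Kx$ with
$\psi^{-1}\circ G\circ\psi=\{\delta_{\ba}\mid\ba\in\G\}$. By
\cite[\S2]{Kur}, the modules $V_\gamma=\psi(\Kx_\gamma)\cap\Rx$ form a
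$\Gamma$-grading of $\Rx$. The group $G$ becomes diagonalizable over an
$R$-algebra $S$ exactly when $S[\x]$ has a system of coordinates which are
homogeneous for the induced grading. If $S$ is a domain, two such systems
have the same degrees up to order \cite[\S3]{Kur}.

We write $C(S)$ for the centralizer of $\{\delta_{\ba}\mid\ba\in\G\}$ in
$\Aut_SS[\x]$. An automorphism is {\it elementary} if it adds to one variable
a polynomial in the others, and fixes the others. A {\it partial system of
coordinates} is a sequence which extends to a system of coordinates. We use
the following known results.

\begin{itemize}
\item[(F1)] If $n=2$ and $S$ is a field or a PID, then $S[\x]$ has a
homogeneous system of coordinates \cite[Prop.~2.2, Thm.~2.3]{Kur}.

\item[(F2)] If $n=2$, $\G$ is nontrivial and $L\supset k$ is a field, then
every element of $C(L)$ has the form
$\epsilon_1\circ\cdots\circ\epsilon_l\circ\tau$, with $\epsilon_j\in C(L)$
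elementary and $\tau\in D_2(L)$ \cite[Lem.~3.3]{Kur}.

\item[(F3)] If $\psi(x_1),\ldots,\psi(x_{n-1})$ is a partial system of
coordinates of $\Rx$, then $G$ is diagonalizable \cite[Lem.~2.4]{Kur}.

\item[(F4)] Let $L$ be a field, and let $f\in L[T][x,y]$ be a coordinate of
$L(T)[x,y]$. Then $f|_{T=0}\in L[g]$ for some coordinate $g$ of $L[x,y]$
(Sathaye~\cite{Sat}; see \cite[Lem.~4.1]{Kur}).

\item[(F5)] Let $S$ be a domain with field of fractions $L$. If
$f,g\in S[x,y]$ generate $L[x,y]$ and have Jacobian determinant in $S^*$, then
$S[f,g]=S[x,y]$ (Keller; see \cite[Cor.~1.1.35]{Essen}).
\end{itemize}

For a submonoid $\Sigma$ of $\Gamma$, let $I_\Sigma$ be the ideal of $\Rx$
generated by the $V_\gamma$ with $\gamma\notin\Sigma$. The next lemma is a
form of the known smoothness of fixed loci and attractors (cf.~\cite{May}).

\begin{lem}\label{lem:smooth}
Assume that every $G_{\p}$ is diagonalizable, and let $c$ be the number of
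indices $i$ with $\gamma_i\notin\Sigma$. Then $\Rx/I_\Sigma$ is smooth over
$R$ of relative dimension $n-c$. In any homogeneous system of coordinates of
$\kappa(\p)[\x]$, exactly $c$ members have degree outside $\Sigma$, and they
generate $I_\Sigma\,\kappa(\p)[\x]$.
\end{lem}

\begin{proof}
Let $S$ be an $R$-algebra, $J$ an ideal with $J^2=0$, and
$\phi:\Rx/I_\Sigma\to S/J$ a homomorphism. Sending $f\in V_\gamma$ to
$\phi(f)t^\gamma$ defines a homomorphism from $\Rx$ to the monoid algebra
$(S/J)[\Sigma]$. Lift it to $\chi:\Rx\to S[\Sigma]\subset S[\Gamma]$. For
$f\in V_\gamma$, let $\chi_0(f)$ be the coefficient of $t^\gamma$ in
$\chi(f)$. All other coefficients lie in $J$, so $\chi_0$ is multiplicative.
It kills $I_\Sigma$ and lifts $\phi$. Since $\Rx$ has finitely many
homogeneous generators, and those of degree outside $\Sigma$ generate
$I_\Sigma$, the quotient is finitely presented. Hence it is smooth.

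In the same way, the image of $I_\Sigma$ in a fiber is generated by the
homogeneous coordinates of degree outside $\Sigma$. So the fibers of
$\Rx/I_\Sigma$ are affine spaces. Smooth morphisms are open and have locally
constant relative dimension. As $\Spec R$ is connected, all fibers have the
dimension $n-c$ of the generic one.
\end{proof}

\section{Centralizer}\label{sect:cent}

In this section and the next, $n=2$ and we write $x,y$ for the variables. We
fix an admissible pair $(d,e)$, and put
$\G=\langle(\zeta,\zeta^e)\rangle$ and $\delta=(\zeta x,\zeta^ey)$. Define
$e'$ by $ee'\equiv1\pmod d$ and $0<e'<d$, and set $m=d+e$. Since $e\nmid d+1$,
we have
$$
ee'\ge 2d+1,\qquad e,e'\ge3 .
$$
An automorphism is {\it tangent to the identity} if it is congruent to
$(x,y)$ modulo $(x,y)^2$. If such an automorphism has coefficients in a
subring of the ground field, then so does its inverse, as one sees by
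inverting it as a power series.

For a field $L\supset k$, let $H(L)$ be the group generated by
$$
E_1(p)=(x,y+p),\ \ p\in x^eL[x^d],\qquad
E_2(q)=(x+q,y),\ \ q\in y^{e'}L[y^d].
$$
By (F2), we have $C(L)=H(L)\circ D_2(L)$. Thus $H(L)$ consists of the
elements of $C(L)$ which are tangent to the identity.

Write $\Phi\in H(L)$ as $\epsilon_1\circ\cdots\circ\epsilon_l$, with
nontrivial factors which are alternately of the types $E_1$ and $E_2$. Put
$\Phi_j=\epsilon_1\circ\cdots\circ\epsilon_j$. We obtain $\Phi_j$ from
$\Phi_{j-1}$ by adding to one component a nonlinear polynomial in the other.
Hence there is a sequence $g_0,\ldots,g_{l+1}$ such that the components of
$\Phi_j$ are $g_j$ and $g_{j+1}$ in some order, and
$$
1=\deg g_0=\deg g_1<\deg g_2<\cdots<\deg g_{l+1}.
$$
In particular, $H(L)$ is the free product of the two groups $\{E_1(p)\}$ and
$\{E_2(q)\}$ (cf.~\cite[\S4]{AZ}). We call $l$ the {\it length} of $\Phi$.

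Let $p_m$ be the coefficient of $x^m$ in $p$, and $q_{e'}$ that of $y^{e'}$
in $q$. Since $H(L)$ is a free product, there is a homomorphism
$\Phi\mapsto\Phi^\flat$ from $H(L)$ to $\Aut_LL[x,y]$ with
$$
E_1(p)^\flat=(x,\,y+p_mx^{m-1}),\qquad
E_2(q)^\flat=(x+q_{e'}y^{e'-1},\,y).
$$
The goal of this section is the following theorem. The difficulty is that the
factors $\epsilon_j$ may have denominators although $\Phi$ has none.

\begin{thm}\label{thm:flat}
Let $S$ be a Krull $k$-domain with field of fractions $L$. If $\Phi\in H(L)$
belongs to $\Aut_SS[x,y]$, then so does $\Phi^\flat$.
\end{thm}

Let $\lambda(\Phi)$ be the sum of the $p_m$, and $\mu(\Phi)$ the sum of the
$q_{e'}$, over all factors of $\Phi$. Both $\lambda$ and $\mu$ are
homomorphisms $H(L)\to L$.

\begin{lem}\label{lem:add}
Let $\Phi=(f,g)\in H(L)$, and let $p$ be the sum of the polynomials in its
factors of type $E_1$. Give $x$ and $y$ the weights $1$ and $e$. Then all
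terms of $f-x$ have weight at least $ee'$, and all terms of $g-y-p$ have
weight at least $e+ee'-1$. Moreover, $\lambda(\Phi)$ is the coefficient of
$x^m$ in $g$, and $\mu(\Phi)$ is the coefficient of $y^{e'}$ in $f$.
\end{lem}

\begin{proof}
Assume that the two bounds hold for $(f,g)$. For a further factor $E_2(q)$,
the terms of $q(g)$ have weight at least $ee'$. For a further factor
$E_1(\tilde p)$, the terms of $\tilde p(f)-\tilde p(x)$ have weight at least
$e-1+ee'$. So the bounds follow by induction on the length. They give the
assertion on $\lambda$, because $m<e+ee'-1$. Exchanging the roles of $x$ and
$y$ gives the assertion on $\mu$.
\end{proof}

Put $\xi=x^{m-1}/y$ and $\eta=y^{e'-1}/x$. These are algebraically
independent. If $\Phi^\flat=(F_1,F_2)$, then induction on the length shows
that $F_1/x$ and $F_2/y$ belong to $L[\xi,\eta]$. We call the nonzero terms
$c\,\xi^\alpha\eta^\beta$ of these two polynomials the {\it terms} of
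$\Phi^\flat$.

\begin{lem}\label{lem:cone}
If $\mu(\Phi)=0$, then every term of $\Phi^\flat$ satisfies
$\beta\le m\alpha$. If $\lambda(\Phi)=0$, then every term satisfies
$\alpha\le e'\beta$.
\end{lem}

\begin{proof}
We prove the first assertion; the second is symmetric. Give $x$ and $y$
rational weights for which $\xi$ has weight $m$ and $\eta$ has weight $-1$.
The assertion says that $\Phi^\flat$ does not lower weights, and this property
is stable under composition. Since $\mu(\Phi)=0$, the automorphism
$\Phi^\flat$ is a product of automorphisms
$$
(F_1,F_2)=(x+cy^{e'-1},y)\circ(x,y+c'x^{m-1})\circ(x-cy^{e'-1},y).
$$
For these we have
$$
F_2/y=1+c'\xi(1+c\eta)^{m-1},\qquad
F_1/x=1+c\eta\bigl(1-(F_2/y)^{e'-1}\bigr).
$$
Each nonconstant term has $\alpha\ge1$ and $\beta\le(m-1)\alpha+1\le m\alpha$.
\end{proof}

Now let $L$ be algebraically closed, with a non-archimedean absolute value
and residue field $\kappa$. For $r,s>0$, consider the norm
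$$
\Bigl\|\sum c_{ij}x^iy^j\Bigr\|_{r,s}=\max|c_{ij}|\,r^is^j .
$$
An automorphism $(f,g)$ tangent to the identity is {\it $(r,s)$-integral} if
$\|f\|_{r,s}\le r$ and $\|g\|_{r,s}\le s$. When $r,s\in|L^*|$, rescaling the
variables turns this into the condition that all coefficients lie in the
valuation ring. So the $(r,s)$-integral automorphisms then form a group.

\begin{lem}\label{lem:stretch}
Let $r,s\in|L^*|$, and let $\Phi\in H(L)$ be $(r,s)$-integral of length
$l\ge2$. If $\epsilon_1$ is of type $E_2$, then there exist $r'\ge r$ in
$|L^*|$ and $0<j<l$ such that $\Phi$ and $\Phi_j$ are $(r',s)$-integral. If
$\epsilon_1$ is of type $E_1$, the same holds with $s$ enlarged instead of $r$.
\end{lem}

\begin{proof}
By symmetry we treat the first case, where $g_1=y$. Write $\Phi=(f,g)$. Since
$l\ge2$, the coordinate $g$ is nonlinear, and so involves $x$. Hence there is
a largest real number $r'\ge r$ for which $\Phi$ is $(r',s)$-integral. One of
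the finitely many monomial inequalities involving $r'$ is then an equality,
so $r'$ lies in the divisible group $|L^*|$. After rescaling the variables,
which normalizes $H(L)$, we may assume that $r'=s=1$. Write
$\|\cdot\|=\|\cdot\|_{1,1}$.

Let $\bar g_j\in\kappa[x,y]$ be the reduction of a scalar multiple of $g_j$ of
norm one. It is nonconstant, since $g_j$ has no constant term.

Suppose that $\bar g_j$ and $\bar g_{j+1}$ are algebraically dependent for
every $0<j<l$. Starting from $\bar g_1\in\kappa[y]$, we get
$\bar g_l\in\kappa[y]$. The reduction $\bar\Phi$ is an automorphism tangent
to the identity, and one of its components is a scalar multiple of
$\bar g_l$. Therefore $\bar\Phi=(x+q(y),y)$ for some $q\in\kappa[y]$. Thus
every term of $f-x$ or of $g$ which involves $x$ has a coefficient of
absolute value less than one. Then $r'$ can be increased, a contradiction.

Hence $\bar g_j$ and $\bar g_{j+1}$ are algebraically independent for some
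$0<j<l$. With $\Phi_j=(f',g')$, it follows that
$\|P(f',g')\|=\|P\|_{\|f'\|,\|g'\|}$ for every $P\in L[x,y]$. Take
$P=\Phi_j^{-1}(x)$, which contains the term $x$. We get $1=\|x\|\ge\|f'\|$.
Likewise $\|g'\|\le1$, so $\Phi_j$ is $(1,1)$-integral.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:flat}$]
Keep $L$ as in Lemma~\ref{lem:stretch}. For $r,s\in|L^*|$, say that
$\Phi^\flat$ is {\it $(r,s)$-bounded} if each of its terms
$c\,\xi^\alpha\eta^\beta$ satisfies
\begin{equation}\label{eq:bound}
|c|\le (s/r^m)^\alpha(r/s^{e'})^\beta=r^{\beta-m\alpha}s^{\alpha-e'\beta}.
\end{equation}
This means that $\Phi^\flat$ is $(r_1,s_1)$-integral, where
$r_1,s_1\in|L^*|$ are determined by $s_1/r_1^{m-1}=s/r^m$ and
$r_1/s_1^{e'-1}=r/s^{e'}$. So the property is stable under products and
inverses.

We claim that $\Phi^\flat$ is $(r,s)$-bounded whenever $\Phi$ is
$(r,s)$-integral. We use induction on the length $l$, for all $r,s$ at once.
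The case $l\le1$ is clear. Let $l\ge2$, and suppose that $\epsilon_1$ is of
type $E_2$. Take $r'$ and $j$ as in Lemma~\ref{lem:stretch}. Both $\Phi_j$ and
$\Phi_j^{-1}\circ\Phi$ are $(r',s)$-integral and of smaller length. Hence
$\Phi^\flat$ is $(r',s)$-bounded.

By Lemma~\ref{lem:add}, we have $|\mu(\Phi)|\le r/s^{e'}$. So for
$\epsilon=E_2(\mu(\Phi)y^{e'})$, the automorphism $\epsilon^\flat$ is both
$(r,s)$-bounded and $(r',s)$-bounded. Thus $(\Phi\circ\epsilon^{-1})^\flat$ is
$(r',s)$-bounded. Its terms satisfy $\beta\le m\alpha$ by
Lemma~\ref{lem:cone}. Since $r\le r'$, it is also $(r,s)$-bounded by
\eqref{eq:bound}. Therefore $\Phi^\flat$ is $(r,s)$-bounded.

If $\epsilon_1$ is of type $E_1$, we enlarge $s$ and argue in the same way,
using $|\lambda(\Phi)|\le s/r^m$, the element
$\epsilon=E_1(\lambda(\Phi)x^m)$ and the second half of
Lemma~\ref{lem:cone}. This proves the claim.

A Krull domain $S$ is an intersection of discrete valuation rings. Extend each
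of the valuations to an algebraic closure and apply the claim with $r=s=1$.
We find that $\Phi^\flat$ has coefficients in $S$, and so does its inverse.
\end{proof}

\section{Part (ii) of Theorem~\ref{thm:main}}\label{sect:counter}

Put $i=d+1-e$, so that $2\le i\le d-2$. Let $\omega\in k^*$ be the image of
$i+2e=d+e+1$. The derivation
$$
D=2x^iy\,\partial_x-i\,x^{i-1}y^2\,\partial_y
$$
raises the weight of Lemma~\ref{lem:add} by $d$, and hence commutes with
$\delta$. By that lemma, its terms do not occur in any element of $H(L)$.
Nevertheless, $D$ can be realized to first order by automorphisms which need
not commute with $\delta$. We use the familiar device of writing a vector
field as a sum of shears (cf.~\cite{EMV}).

\begin{lem}\label{lem:theta}
There exists $\Theta\in\Aut_{k[T]}k[T][x,y]$, tangent to the identity and of
Jacobian determinant one, with $\Theta\equiv\id+TD\pmod{T^2}$.
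\end{lem}

\begin{proof}
For $c,t\in k$, consider the automorphism which fixes $x+cy^2$ and sends $y$
to $y-tT(x+cy^2)^i$. It is tangent to the identity, has Jacobian determinant
one, and is congruent to $\id+tTD_c$ modulo $T^2$, where
$$
D_c=(x+cy^2)^i(2cy\,\partial_x-\partial_y).
$$
As a polynomial in $c$, the derivation $D_c$ has degree at most $i+1<d$, and
its linear coefficient is $D$. Since $k$ has more than $d$ elements, $D$ is a
$k$-linear combination of the $D_c$. Let $\Theta$ be the product of the
corresponding automorphisms.
\end{proof}

\begin{prop}\label{prop:dim2}
Let $A=k[a,b]$ be the polynomial ring. There exists
$\sigma\in\Aut_AA[x_1,x_2]$, conjugate to $\delta$ over $A_a$, with the
following property. Let $A\to S$ be a homomorphism to a Krull domain such that
$ab\ne0$ in $S$, and $(a,b)S$ is a proper ideal contained in no prime ideal of
height one. Then $\langle\sigma\rangle$ is not diagonalizable over $S$.
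\end{prop}

\begin{proof}
{\it Step 1: construction.} In $A_a[x,y]$, put $u=ax$, $v=a^ey$, and
$$
U=by+x^e,\qquad X=x-\frac{b^{e'-2}U^{e'}}a,\qquad Y=\frac{U-X^e}b .
$$
Here $Y$ lies in $A_a[x,y]$ because $X\equiv x\pmod b$. The ring $B_0=A[X,Y]$
contains
$$
U=bY+X^e,\qquad u=aX+b^{e'-2}U^{e'},\qquad v=\frac{a^eU-u^e}b,
$$
where the last numerator is divisible by $b$ in $B_0$ by the first two
formulas. Hence $A[u,v]\subset B_0$, $(B_0)_a=A_a[x,y]$ and
$(B_0)_b=A_b[X,U]$.

Let $\theta$ be the automorphism of $A[u,v]$ obtained from $\Theta$ by using
the variables $u,v$ and setting $T=a^{e-1}$. Extend it to $A_{ab}[x,y]$, and
put $B=\theta(B_0)$. Then $B$ is a polynomial ring in two variables over $A$,
it contains $A[u,v]$, and
\begin{equation}\label{eq:Ba}
B_a=A_a[x,y].
\end{equation}

We compute $B_b=A_b[\theta(X),\theta(U)]$. Put $z=bv+u^e=a^eU$. With $D$
written in $u,v$, we have
$$
Dz=2e\,u^{i+e-1}v-i\,b\,u^{i-1}v^2=-\omega u^m/b+hz
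$$
for some $h\in A_b[u,v]$, as one sees by substituting $v=-u^e/b$. Since
$2(e-1)\ge e+1$, we obtain
$$
(1-a^{e-1}h)\,\theta(z)\equiv z-\omega a^{e-1}u^m/b
\pmod{a^{e+1}A_b[u,v]}.
$$
Dividing by $a^e$, we see that
$$
U_1=by+x^e-\omega a^{m-1}x^m/b
$$
belongs to $\theta(U)+aB_b$. Put $X_1=x-b^{e'-2}U_1^{e'}/a$. Since
$\theta(u)\equiv u\pmod{aB_b}$, we have
$aX_1\equiv a\,\theta(X)\equiv0\pmod{aB_b}$, so $X_1\in B_b$. The pairs
$(X_1,U_1)$ and $(\theta(X),\theta(U))$ both generate $A_{ab}[x,y]$, and both
have Jacobian determinant $b$ with respect to $x,y$. By (F5), it follows that
\begin{equation}\label{eq:Bb}
B_b=\Psi(A_b[x,y]),
\end{equation}
where
$$
\Psi=(X_1,U_1/b)=E_1\Bigl(\frac{x^e}b-\frac{\omega a^{m-1}x^m}{b^2}\Bigr)
\circ E_2\Bigl(-\frac{b^{2e'-2}y^{e'}}a\Bigr).
$$
As $\Psi$ commutes with $\delta$, both $B_a$ and $B_b$ are stable under
$\delta$. So is $B=B_a\cap B_b$. We let $\sigma$ be the restriction of $\delta$
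to $B\simeq A[x_1,x_2]$.

\smallskip
{\it Step 2: applying $\flat$.} Let $L$ be the field of fractions of $S$.
Suppose that $S\otimes_AB\subset L[x,y]$ has a homogeneous system of
coordinates $\Phi$. After reordering, $\Phi$ belongs to $C(L)$. By
\eqref{eq:Ba} and \eqref{eq:Bb},
$$
\Phi\in\Aut_{S_a}S_a[x,y],\qquad\Psi^{-1}\circ\Phi\in\Aut_{S_b}S_b[x,y].
$$
The hypothesis on $S$ gives $S_a\cap S_b=S$. The two automorphisms have the
same diagonal linear part, whose entries therefore lie in $S^*$. After
rescaling, we may assume that $\Phi\in H(L)$.

Write $\Phi^\flat=(F_1,F_2)$ and $\Psi^\flat=(x',y')$.
Theorem~\ref{thm:flat}, applied to $S_a$ and $S_b$, gives
$S_a[F_1,F_2]=S_a[x,y]$ and $S_b[F_1,F_2]=S_b[x',y']$. Hence
\begin{equation}\label{eq:inter}
S[F_1,F_2]=S_a[x,y]\cap S_b[x',y'].
\end{equation}

\smallskip
{\it Step 3: the contradiction.} Put $w=b^2y'$. The definition of $\flat$
yields
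\begin{equation}\label{eq:uw}
w=b^2y-\omega u^{m-1},\qquad u=ax'+w^{e'-1}.
\end{equation}
These relations show that $u,w,y,x'$ belong to the ring \eqref{eq:inter}. Let
$\m$ be a maximal ideal of $S$ containing $a$ and $b$. By \eqref{eq:uw}, the
image of $u$ in the polynomial ring $(S/\m)[F_1,F_2]$ is a root of
$$
P(t)=t-(-\omega t^{m-1})^{e'-1},
$$
and so is a constant. Since $u,F_1,F_2$ all vanish at $x=y=0$, this constant
is zero. Thus $u\in\m S[F_1,F_2]$.

On the other hand, $P$ has a nonzero root $u_0$ in an algebraic closure
$\bar k$, because $\omega\ne0$. Consider the $L$-homomorphism
$L[x,y]\to L\otimes_k\bar k$ with $x\mapsto u_0/a$ and $y\mapsto0$. By
\eqref{eq:uw}, it sends $x'$ to $0$ and $y'$ to $-\omega u_0^{m-1}/b^2$. So it
maps the ring \eqref{eq:inter} into
$$
(S_a\otimes_k\bar k)\cap(S_b\otimes_k\bar k)=S\otimes_k\bar k .
$$
It sends $u$ to the unit $u_0$, which must then lie in the proper ideal
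$\m\otimes_k\bar k$. This is a contradiction.
\end{proof}

We now prove Theorem~\ref{thm:main} (ii). If \eqref{eq:cond} fails, then one
of the following three cases occurs.

\smallskip
{\it Case 1: $\dim R\ge2$.} The normalization $\bar R$ is a Krull domain
\cite[(33.10)]{Nag}, and has a prime ideal $\mathfrak P$ of height at least
two. Put $S=\bar R_{\mathfrak P}$, and take $0\ne a\in\mathfrak P\cap R$. The
primes of $S$ of height one containing $a$ form a finite nonempty set. By
incomparability, none of them contains $\mathfrak P\cap R$. So we can choose
$b\in\mathfrak P\cap R$ outside all of them. By Proposition~\ref{prop:dim2},
the base change of $\sigma$ along $A\to R$ is not diagonalizable over $S$,
and hence not over $R$.

\smallskip
{\it Case 2: $R$ is not seminormal.} Take $t\in K\setminus R$ with
$t^2,t^3\in R$. Put $S=R[t]$, so that $t^2S\subset R$. Let
$\theta=\Theta|_{T=t}$ and $\sigma=\theta\circ\delta\circ\theta^{-1}$. Since
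$D$ commutes with $\delta$, we have $\sigma\equiv\delta\pmod{t^2S}$. So
$\sigma$ is an automorphism of $R[x,y]$ of order $d$.

Suppose that $\Phi^{-1}\circ\sigma\circ\Phi$ is diagonal for some
$\Phi\in\Aut_RR[x,y]$. After reordering the components of $\Phi$ and
multiplying them by units, we have $\Phi=\theta\circ\Psi$, where $\Psi\in H(K)$
has coefficients in $S$. Modulo $t^2S$,
$$
\Phi(x)\equiv\Psi(x)+tD\Psi(x),\qquad\Phi(y)\equiv\Psi(y)+tD\Psi(y).
$$
The monomials $x^iy$ and $x^{i-1}y^2$ have weights $d+1$ and $m$. By
Lemma~\ref{lem:add}, the coefficient of $x^iy$ in $\Phi(x)$ is congruent to
$2t$, and that of $x^{i-1}y^2$ in $\Phi(y)$ to $-it$. Hence
$\omega t=(i+2e)t$ belongs to $R$, a contradiction.

\smallskip
{\it Case 3: $\dim R\le1$ and $\Pic R\ne0$.} Let $M$ be a non-free invertible
module. By Serre's splitting theorem, $M\oplus M^{-1}$ is free, so its
symmetric algebra is $R[x,y]$. Let $\sigma$ act by $\zeta$ on $M$ and by
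$\zeta^e$ on $M^{-1}$. In a homogeneous system of coordinates, the linear part
of the member with eigenvalue $\zeta$ would generate $M$. So no such system
exists. This completes the proof of Theorem~\ref{thm:main} (ii).

\section{Residual variables}\label{sect:res}

We follow the outline of \cite[\S5]{Kur}, with Lemma~\ref{lem:smooth} in place
of the arguments which use regularity and unique factorization. Two results on
a noetherian seminormal domain $R$ are needed. The first is
$\Pic\Rx=\Pic R$, due to Traverso and Swan~\cite{Swan}. The second is due to
Bhatwadekar--Dutta~\cite[Rem.~3.4]{BD}: if the images of
$f_1,\ldots,f_{n-1}\in\Rx$ form a partial system of coordinates of
$\kappa(\p)[\x]$ for every $\p$, then $f_1,\ldots,f_{n-1}$ form one of $\Rx$.

\begin{proof}[Proof of Theorem~$\ref{thm:n}$ {\rm (i)}]
We may assume that $\gamma_i\notin\Sigma^{(i)}$ for all $i<n$. Then
$\gamma_1,\ldots,\gamma_{n-1}$ are distinct. By Lemma~\ref{lem:smooth}, the
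ideal $I_{\Sigma^{(i)}}$ defines a smooth $R$-scheme of relative dimension
$n-1$. It is therefore invertible. Since $\Pic\Rx=0$, it has a generator
$f_i$. Over $K$ the ideal is generated by $\psi(x_i)$. So after rescaling
$\psi$ we have $f_i=\psi(x_i)\in V_{\gamma_i}$.

Fix a homogeneous system of coordinates of $\kappa(\p)[\x]$. By
Lemma~\ref{lem:smooth}, the image of $f_i$ is a nonzero scalar multiple of one
of its members. These members are distinct, since their degrees are. By the
result of Bhatwadekar--Dutta, $f_1,\ldots,f_{n-1}$ is a partial system of
coordinates of $\Rx$. Now apply (F3).
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:small}$]
By (F1) and Theorem~\ref{thm:n} (i), we may assume that each of
$\gamma_1,\gamma_2$ is a nonnegative multiple of the other. Then each of them
generates $\Gamma$. If $\Gamma$ is finite, then $\G$ is trivial or of the
excluded form. Otherwise $\Gamma=\Z$ and $\gamma_1=\gamma_2=1$. The grading is
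then nonnegative, with $V_0=R$. For $I=\bigoplus_{j>0}V_j$, the module $I/I^2$
is the conormal module of a section of $\A^2_R$, so it is free of rank two. It
is concentrated in degree one, because this holds over $K$. Hence $V_1$ is
free of rank two, and a basis of $V_1$ generates the algebra $R[x_1,x_2]$.
\end{proof}

\section{Part (i) of Theorem~\ref{thm:main}}\label{sect:dim1}

We first treat local rings by descent from the normalization, as is usual for
affine fibrations (cf.~\cite{AB}).

\begin{lem}\label{lem:local}
Problem~$\ref{prob:1}$ has an affirmative answer for $n=2$ if $(R,\m)$ is a
noetherian seminormal local domain of dimension one.
\end{lem}

\begin{proof}
We may assume that $G$ is nontrivial. By the Krull--Akizuki theorem, the
normalization $S$ is a semilocal PID. Let $J$ be its Jacobson radical, and
$t\in J$. The conductor of $R[t]$ into $R$ is nonzero, so it contains a power
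of $\m R[t]$, and hence a power of $t$. Thus $t^j\in R$ for all large $j$.
Seminormality and descending induction on $j$ give $t\in R$. Therefore $J=\m$.

By (F1), there are homogeneous systems of coordinates $F$ of $S[x_1,x_2]$ and
$F'$ of $(R/\m)[x_1,x_2]$. After reordering, we have $F'=\bar F\circ\phi$ over
$S/J$, with $\phi\in C(S/J)$. The ring $S/J$ is a finite product of fields. By
(F2), $\phi$ is a product of elementary and diagonal elements of $C(S/J)$, and
all of these lift to $C(S)$. So we may assume that $\bar F=F'$. Then $F$ has
coefficients in $R$, and its Jacobian determinant lies in $S^*\cap R=R^*$. We
conclude by (F5).
\end{proof}

Now let $R$ satisfy \eqref{eq:cond}. By Corollary~\ref{cor:small}, we may
assume that $\gamma_1,\gamma_2\ne0$. Put $I=I_{\{0\}}$. By
Lemma~\ref{lem:smooth}, the algebra $\Rx/I$ is \'etale with fibers
$\kappa(\p)$, so it equals $R$. Hence $I/I^2$ is free of rank two. It is
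graded, with components in the degrees $\gamma_1$ and $\gamma_2$ only. Since
$\Pic R=0$, it has a basis $\ell_1,\ell_2$ with $\deg\ell_j=\gamma_j$.

Call $s\in R$ {\it good} if $s=0$, or if $R_s[\x]$ has a homogeneous system of
coordinates whose classes in $(I/I^2)_s$ are $\ell_1,\ell_2$. By
Lemma~\ref{lem:local} and a linear change of coordinates, no maximal ideal
contains all good elements. Multiples of good elements are good. So it suffices
to show that the sum of good elements $s_0,s_1$ is good. We use the patching
argument of Quillen and Bass--Connell--Wright~\cite{BCW}.

We may assume that $s_0$, $s_1$ and $s_0+s_1$ are nonzero and, after
localizing, that $s_0+s_1$ is a unit. Let $F_0$ and $F_1$ be the given systems
over $R_{s_0}$ and $R_{s_1}$. Then $F_1=F_0\circ\phi$, where
$\phi=(f,g)\in C(R_{s_0s_1})$ is tangent to the identity. Put
$$
\phi_T=\bigl(T^{-1}f(Tx_1,Tx_2),\,T^{-1}g(Tx_1,Tx_2)\bigr)
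\in C(R_{s_0s_1}[T]).
$$
We have $\phi_T\equiv\id\pmod T$ and
$\phi_T^{-1}\circ\phi_{T+T'}\equiv\id\pmod{T'}$. For large $N$, write
$1=t+t'$ with $t\in s_1^NR$ and $t'\in s_0^NR$. The two congruences give
$\phi_t\in C(R_{s_0})$ and $\phi_t^{-1}\circ\phi\in C(R_{s_1})$. Hence
$$
F_0\circ\phi_t=F_1\circ(\phi_t^{-1}\circ\phi)^{-1}
$$
is a system of the required kind over both $R_{s_0}$ and $R_{s_1}$, and so
over $R$. This completes the proof of Theorem~\ref{thm:main} (i).

\section{Affine plane fibrations}\label{sect:DW}

In this section, $k$ is any field, $A$ and $B$ are as in
Theorem~\ref{thm:DW}, and $K=k(a,b)$. Put
$$
P_1=z^5Q+a^7,\qquad P_2=Q^4,\qquad I=(P_1,P_2)\subset A[z].
$$
The ideal $I$ contains $a^{28}$, and hence also a power of $b$. We grade $B$ by
$$
\deg a=\deg b=\deg z=1,\qquad\deg x=-6,\qquad\deg y=-7 .
$$

The fiber of $B$ over $\m=(a,b)$ is $k[x,y]$. For a prime ideal $\p\ne\m$,
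choose $\alpha,\beta\in A_{\p}[z]$ with $\alpha P_1+\beta P_2=1$, and put
$\tau_{\p}=\beta x-\alpha y$. Then
\begin{equation}\label{eq:tau}
B_{\p}=A_{\p}[z,\tau_{\p}],\qquad x=\alpha z+P_2\tau_{\p},\qquad
y=\beta z-P_1\tau_{\p}.
\end{equation}
So all fibers of $B$ are affine planes. With $\tau=\tau_{(0)}$, we have
$K\otimes_AB=K[z,\tau]$, and \eqref{eq:tau} gives $\tau_{\p}-\tau\in zK[z]$.

For stable triviality we use a well-known lemma (cf.~\cite{Rus}).

\begin{lem}\label{lem:russell}
Let $S$ be a domain, $0\ne t\in S$, $f\in z+tS[z]$ and $N\ge1$. Then
$f_1=f+t^Nw$ is a coordinate of $S[z,w]$.
\end{lem}

\begin{proof}
Modulo $t^N$, the polynomial $f$ has an inverse $g\in S[z]$ under composition.
Put $f_2=(g(f_1)-z)/t^N\in S[z,w]$. Then $z=g(f_1)-t^Nf_2$, and
$t^Nw=f_1-f(g(f_1)-t^Nf_2)$ belongs to $t^NS[f_1,f_2]$.
\end{proof}

Let $P=z-P_1x-P_2y$. Since $a^{28}\in I$, adding suitable $A[z]$-multiples of
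$w$ to $x$ and $y$ transforms $P$ into $P+a^{28}w$. By
Lemma~\ref{lem:russell}, the polynomial $P_0=P|_{a=0}=z-b^2xz^5-b^8y$ satisfies
$k[b,x][z,y]=k[b,x][P_0,y_0]$ for some $y_0$. Apply the lemma again, with
$S=A[x,y_0]$, $t=a$, and $P_0$ as the variable. It shows that $P+a^{28}w$ is a
coordinate of $A[x,y,z,w]$. Hence $B[w]$ is a polynomial ring in three
variables over $A$.

In particular, $B$ is a domain and a direct summand of a free $A$-module. So
$B$ is an $\A^2$-fibration, and $B=\bigcap B_{\p}$, where $\p$ runs over the
primes of height one.

The remaining assertion of Theorem~\ref{thm:DW} follows from the next
proposition. Indeed, elements of nonnegative degree become constants in
$B/\m B=k[x,y]$. So two such elements cannot generate $B_{\m}$ over $A_{\m}$.

\begin{prop}\label{prop:nonneg}
If $f\in B$ is a coordinate of $K[z,\tau]$, then all homogeneous components of
$f$ have nonnegative degree.
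\end{prop}

The idea of confining all coordinates to a proper subalgebra by passing to
initial forms goes back to Makar-Limanov~\cite{ML} and Derksen; invariants of
this kind also detect the examples of \cite{OAI,ADWW}. We need three lemmas.

\begin{lem}\label{lem:order}
We have $I\cap A\subset\m^{28}$.
\end{lem}

\begin{proof}
Substitute $z=1$, and substitute for $a$ the series $-b^2+\cdots\in k[[b]]$
which solves $a+b^2+a^7=0$. Then $P_1$ becomes $0$ and $P_2$ becomes $a^{28}$.
So every element of $I$ acquires order at least $56$ in $b$. The monomials of
$A$ of degree $j$ acquire distinct orders, all at most $2j$. Hence a nonzero
form in $I\cap A$ has degree at least $28$. The ideal $I\cap A$ is homogeneous,
so the lemma follows.
\end{proof}

\begin{lem}\label{lem:lc}
Let $0\ne h\in B$ have degree $N$ in $\tau$, with leading coefficient
$c\in K[z]$. Then $c\in I^N\subset A[z]$. If $h$ is homogeneous, then $c$ is
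homogeneous of degree $\deg h+14N$.
\end{lem}

\begin{proof}
Represent $h$ by a polynomial, homogeneous if $h$ is, whose total degree $N'$
in $x,y$ is minimal. Let $h^*(x,y)$ be its part of total degree $N'$. By
\eqref{eq:tau}, the coefficient of $\tau^{N'}$ in $h$ is $h^*(P_2,-P_1)$. If
this vanished, then $P_1x+P_2y$ would divide $h^*$, since $P_1$ and $P_2$ are
coprime in $A[z]$. We could then lower $N'$. Hence $N'=N$ and
$c=h^*(P_2,-P_1)$. Finally, $\deg P_2-\deg x=\deg P_1-\deg y=14$.
\end{proof}

\begin{lem}\label{lem:newton}
Let $g$ be a coordinate of $K[z,\tau]$, and let $h\in K[g]$ have degree
$N\ge1$ in $\tau$. Then there exists $\tau'\in\tau+zK[z]$ such that
$$
h=\sum_{2i+j\le N}c_{ij}z^i(\tau')^j,\qquad c_{ij}\in K.
$$
\end{lem}

\begin{proof}
By the Jung--van der Kulk theorem, there is a sequence $g_0=z,g_1,\ldots,g_l$
with $K[g_l]=K[g]$, in which any two consecutive members generate
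$K[z,\tau]$. Take a shortest one. Then $l\ge1$, and we may assume that
$\tau'=g_1$ lies in $\tau+zK[z]$. We have $g_{j+1}=c_jg_{j-1}+p_j(g_j)$ with
$c_j\in K^*$ and a polynomial $p_j$. Here $\deg p_j\ge2$, since otherwise the
sequence could be shortened.

Give $z$ and $\tau'$ the weights $2$ and $1$. By induction on $j\ge1$, the
weighted degree of $g_j$ equals its degree in $\tau'$, and these degrees
increase strictly. The same equality then holds for $h\in K[g_l]$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:nonneg}$]
Let $h$ be the homogeneous component of $f$ of lowest degree. Let $\rho$ be the
$k[T^{\pm1}]$-automorphism of $B[T^{\pm1}]$ which multiplies the elements of
$B$ of degree $j$ by $T^j$. It preserves $A[T^{\pm1}]$, so it extends to a ring
automorphism of $K(T)[z,\tau]$ which preserves $K(T)$. Hence
$T^{-\deg h}\rho(f)$ is a coordinate of $K(T)[z,\tau]$. It lies in $B[T]$, and
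its value at $T=0$ is $h$. By (F4), we have $h\in K[g]$ for a coordinate $g$ of
$K[z,\tau]$.

Let $N$ and $c$ be as in Lemma~\ref{lem:lc}. If $N=0$, then $h\in A[z]$ and we
are done. Assume that $N\ge1$, and take $\tau'$ as in Lemma~\ref{lem:newton}.
Then $c=c_{0N}$ belongs to $K\cap A[z]=A$.

For a prime $\p$ of height one, let $\nu_{\p}\ge0$ be the least integer with
$\p^{\nu_{\p}}\tau'\subset B_{\p}$. Almost all $\nu_{\p}$ are zero. Let $\pi$
generate the principal ideal $\prod\p^{\nu_{\p}}$. Then $\pi\tau'\in B$, so
$\pi\in I\cap A\subset\m^{28}$ by Lemmas~\ref{lem:lc} and \ref{lem:order}.

We claim that $\pi^N$ divides $c^2$. Fix $\p$ with $\nu=\nu_{\p}>0$. Let $v$ be
its valuation, extended to $K[z]$ by taking the minimum over the coefficients.
Put $t=\pi\tau_{\p}$ and $t'=\pi\tau'$. By the choice of $\nu$, we have
$t'=t+q$, with $q\in zK[z]$ and $v(q)=0$. Write
$$
h=\sum_{j=0}^Nh_j\tau_{\p}^j=\sum_{j=0}^N\pi^{-j}h_jt^j,\qquad
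h_j\in A_{\p}[z],\quad h_N=c .
$$
Let $j$ be the least index for which $v(\pi^{-j}h_j)$ is minimal. Multiply $h$
by an element of $K^*$ so that it becomes a primitive polynomial of
$A_{\p}[z,t]=A_{\p}[z,t']$, and let $\bar h\ne0$ be its reduction modulo $\p$.
Then $t^j$ divides $\bar h$.

In the variables $z,t'$, the polynomial $\bar h$ has degree at most $N/2$ in
$z$ by Lemma~\ref{lem:newton}, whereas $t=t'-\bar q$ has positive degree in
$z$. Hence $j\le N/2$, and
$$
v(c)-N\nu\ge v(h_j)-j\nu\ge-N\nu/2 .
$$
Thus $2v(c)\ge N\nu$, which proves the claim.

It follows that $c^2\in\m^{28N}$. So the form $c$ has degree at least $14N$,
and $\deg h=\deg c-14N\ge0$ by Lemma~\ref{lem:lc}.
\end{proof}

This completes the proof of Theorem~\ref{thm:DW}.

\begin{proof}[Proof of Theorem~$\ref{thm:n}$ {\rm (ii)}]
By Theorem~\ref{thm:DW}, we may identify $A[\x]$ with $B[w_3,\ldots,w_n]$. Let
$G={\mathcal H}^{n-2}$ fix $B$ and scale the variables $w_j$. All fibers of $B$
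are affine planes, so every $G_{\p}$ is diagonalizable, with
$\G=\{1\}^2\times{\mathcal H}^{n-2}$. The elements $\phi(f)-f$, for $\phi\in G$
and $f\in A[\x]$, generate the ideal $(w_3,\ldots,w_n)$. If $G$ were
diagonalizable, this ideal would be generated by a partial system of
coordinates. The quotient $B$ would then be a polynomial ring over $A$,
contrary to Theorem~\ref{thm:DW}.
\end{proof}

\end{document}
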